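\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=25truemm]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\hf}{\tfrac12}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\title[The non-tempered Gan--Gross--Prasad problem for $\U(p,q)$]
{The local non-tempered Gan--Gross--Prasad problem for real unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which $L$-packets of Arthur type of real unitary groups admit a Bessel or a Fourier--Jacobi model, in every codimension.
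The relevance condition conjectured by Gan--Gross--Prasad is not necessary, and we find all the exceptions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The local Gan--Gross--Prasad conjectures \cite{GGP1} describe the Bessel and Fourier--Jacobi models of representations in generic $L$-packets of classical groups.
Over $p$-adic fields, their proof was completed by Atobe \cite{At}, after work of Waldspurger, M\oe glin--Waldspurger, Beuzart-Plessis and Gan--Ichino.
For real unitary groups, they are theorems of He \cite{He}, Beuzart-Plessis \cite{BP} and Xue \cite{X1,X2,X3}.

Genericity excludes many local components of automorphic representations.
In \cite{GGP3}, Gan--Gross--Prasad extended their conjectures to $L$-packets of Arthur type, by means of a condition called relevance.
For general linear groups, this extension was proven by Gurevich \cite{Gu} (one direction) and Chan \cite{Cha} over $p$-adic fields, and by Chen--Chen \cite{CC} over archimedean fields.
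For $p$-adic Bessel models, Chen--Chong--Wang \cite{CCW} showed, assuming some expected properties of $A$-packets, that relevance is sufficient.
They also found that it is not necessary, and proposed several ways to repair the conjecture.

In this paper, we give the exact answer for real unitary groups.
Let $W\subset V$ be either hermitian spaces over $\C$ with $W^\perp$ split of odd dimension (case (B)), or skew-hermitian spaces with $W^\perp$ split of even dimension (case (FJ)).
The unitary characters of $\C^\times$ are
\[
\chi_u(z)=z^u\bar z^{-\bar u},\qquad u\in\hf\Z+i\R.
\]
In case (B) we put $h=0$.
In case (FJ) we fix $h\in\hf+\Z$ and a Weil representation $\omega$ with splitting character $\chi_h$.
For irreducible representations $\pi$ of $\U(V)$ and $\sigma$ of $\U(W)$, let $m(\pi,\sigma)$ be the dimension of the space of Bessel or Fourier--Jacobi functionals on $\pi\otimes\sigma^\vee$.
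In the basic cases, where $\dim W^\perp\leq1$, this space is
\[
\Hom_{\U(W)}(\pi,\sigma)\quad\text{or}\quad\Hom_{\U(V)}(\pi\otimes\omega,\sigma).
\]
One has $m(\pi,\sigma)\leq1$ by \cite{SZ,JSZ,LS}.

Let $\psi$ and $\psi'$ be $A$-parameters of $\U(V)$ and $\U(W)$.
We regard them as sums of representations $\chi_u\boxtimes S_k$ of $\C^\times\times\SL_2(\C)$, where $\dim S_k=k$.
The associated $L$-parameters $\phi$ and $\phi'$ are obtained by replacing $\chi_u\boxtimes S_k$ with $\bigoplus_{i=1}^k\chi_u|\cdot|^{(k+1)/2-i}$.
For $j\geq0$, we put
\[
n_j(u)=\text{multiplicity of $\chi_u|\cdot|^{j/2}$ in $\phi$},\qquad
n'_j(u)=\text{multiplicity of $\chi_u|\cdot|^{j/2}$ in $\phi'\otimes\chi_h^{-1}$}.
\]
We call $(\phi,\phi')$ \emph{distinguished} if $m(\pi,\sigma)\neq0$ for some $(\pi,\sigma)$ in the Vogan $L$-packet $\Pi_\phi\times\Pi_{\phi'}$, on a relevant pure inner form.
Solving the equations which define relevance in \cite[\S3]{GGP3}, one can state the existence part of \cite[Conjecture 6.1]{GGP3} as follows.

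\begin{conj}\label{conj}
The pair $(\phi,\phi')$ is distinguished if and only if $(\psi,\psi')$ is relevant, that is,
\[
n_{j+1}(u)\leq n'_j(u)\quad\text{and}\quad n'_{j+1}(u)\leq n_j(u)\qquad\text{for all $u$ and all $j\geq0$}.
\]
\end{conj}

We say that $u$ is \emph{good} for $\phi$ if $u\in\frac{\dim V-1}{2}+\Z$, and good for $\phi'$ if $u\in\frac{\dim V}{2}+\Z$.
Put
\[
\varepsilon(u)=
\begin{cases}
1&\text{if $u$ is good for $\phi$ and $n_0(u)=n_2(u)=n'_1(u)+1$},\\
0&\text{otherwise}.
\end{cases}
\]
Consider the condition that, for all $u$,
\begin{equation}\tag{$*$}
\left\{
\begin{aligned}
n_{j+1}(u)&\leq n'_j(u)\qquad(j\geq2),\\
n_2(u)&\leq n'_1(u)+\varepsilon(u),\\
n_1(u)&\leq n'_0(u)-\varepsilon(u-\hf)-\varepsilon(u+\hf).
\end{aligned}
\right.
\end{equation}
Let $(*')$ be the same condition with the roles of the two parameters exchanged.
Our main result is the following.

\begin{thm}\label{main}
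In both cases $(B)$ and $(FJ)$, the pair $(\phi,\phi')$ is distinguished if and only if $(*)$ and $(*')$ hold.
The pair $(\pi,\sigma)$ with $m(\pi,\sigma)\neq0$ is then unique, and it is given by the root number character of \cite[\S17]{GGP1}.
\end{thm}

For a relevant pair, $\varepsilon$ vanishes identically.
The main content of the theorem is therefore the classification of the distinguished pairs which are not relevant.
If $(*)$ holds and $\varepsilon(u)=1$, then $\psi$ contains $\chi_u\boxtimes S_3$ but not $\chi_u\boxtimes S_1$.
Conjecture \ref{conj} is thus true unless one of the two parameters has such a summand.
The smallest exception is given by the trivial representations of $\U(2,1)\supset\U(2)$, the real analogue of an example in \cite{CCW}.

As noted in \cite{CCW}, that example still satisfies \cite[Conjecture 7.1]{GGP3}, which only asks that $\pi$ and $\sigma$ lie in the $A$-packets of \emph{some} relevant pair.
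This weaker statement fails when two exceptions overlap.

\begin{cor}\label{Apacket}
In case $(B)$ with $\dim V=5$ and $\dim W=4$, there are representations $\pi$ and $\sigma$ of Arthur type with $m(\pi,\sigma)=1$ which do not lie in the $A$-packets of any relevant pair.
\end{cor}

We do not obtain the branching law for arbitrary irreducible representations, nor for the members of an $A$-packet outside its $L$-packet.
The real orthogonal and symplectic-metaplectic cases are not treated either.

Let us explain the idea of the proof.
The product of the standard modules of $\pi$ and $\sigma$ carries at most one invariant form $\ell$, up to a scalar.
We must decide whether $\ell$ descends to the Langlands quotients.
After tensoring with the standard representation, $\ell$ gives a vector in a finite-dimensional space on which a Casimir operator acts.
We show that the minimal polynomial of this vector changes by a simple rule under parabolic induction (Proposition \ref{rec}).
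A constituent on which $\ell$ induces a nonzero form has a minimal polynomial dividing that of $\ell$.
Under $(*)$, this forces its Langlands exponents to be as large as those of $\pi$, so that it is $\pi$ itself.
Conversely, certain translation functors kill $\pi$, and this bounds the minimal polynomial.

The construction of new symmetry breaking operators from the standard representation, and the stability of multiplicities under translation, are ideas of Harris, Kobayashi and Speh \cite{HKS,KS}.
The method of enlarging the two groups in turn is due to M\oe glin--Waldspurger \cite{MW}.
We use its archimedean form, due to Xue \cite{X2} and C.~Chen \cite{Ch}.

\subsection*{Notations}
We put $|z|=z\bar z$ for $z\in\C^\times$.
Representations of real groups are Casselman--Wallach representations, tensor products are completed, and linear forms are continuous.
Normalized parabolic induction is denoted by $\times$ and $\rtimes$.

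\section{Preliminaries}

\subsection{Standard modules}
For $a,b\in\C$ with $a+b\in\Z$, let $[a,b]$ be the character $z\mapsto z^b\bar z^{-a}$.
We call it an \emph{arc} with left end $a$, right end $b$ and \emph{span} $\mathrm{Re}(b-a)$.
Thus $\chi_u|\cdot|^{j/2}=[\bar u-\frac j2,u+\frac j2]$ has span $j$.

An irreducible representation $\pi$ is the unique irreducible quotient of its standard module
\[
S(\pi)=\delta_1\times\dots\times\delta_r\rtimes\pi_0,
\]
where $\pi_0$ is irreducible tempered and the $\delta_i$ have positive, non-increasing spans.
We call the $\delta_i$ the \emph{proper arcs} of $\pi$.
The parameter of $\pi_0$ consists of characters $\chi_u$ of good parity and of pairs $[\bar u,u]\oplus[u,\bar u]$ of other characters.
We call the former $u$ the \emph{free letters} of $\pi$, and regard the latter pairs as arcs of span $0$.
The infinitesimal character of $\pi$ is the multiset of all ends of arcs and all free letters.
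Its elements are the \emph{letters} of $\pi$, and those of $\pi_0$ are the \emph{tempered letters}.

We say that $[a,b]$ \emph{encloses} $[a',b']$ if $a'-a$ and $b-b'$ are positive integers.
If neither of two arcs encloses the other, their product is an irreducible representation of $\GL_2(\C)$, so they may be interchanged.

Let $\|\pi\|^2$ be the sum of the squares of the spans of the arcs of $\pi$.
The Langlands exponents govern the growth of matrix coefficients \cite[Chapter IV]{BW}, which gives the following.
\begin{itemize}
\item[(L1)] Every constituent $\pi_1$ of the kernel of $S(\pi)\to\pi$ satisfies $\|\pi_1\|<\|\pi\|$.
\item[(L2)] For a constituent of $S(\pi)$, the largest span and the sum of the spans are at most those of $\pi$.
For a constituent of $V\otimes S(\pi)$, they exceed those of $\pi$ by at most $1$.
\end{itemize}

\subsection{Translation functors}
On $V\otimes\pi$ we have the operator
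\[
x=\sum_{i,j}e_{ij}\otimes E_{ji}+\hf\dim V.
\]
Let $F_v\pi$ be its generalized eigenspace for the eigenvalue $v+\hf$.
The exact functor $F_v$ replaces one letter $v$ by $v+1$.
The functor $E_v$, defined in the same way with $V^*$, replaces one letter $v$ by $v-1$.

Let $f_v(\pi)$ be the largest $k$ with $F_v^k\pi\neq0$.
By the tensor identity, $F_v$ obeys the Leibniz rule for parabolic and for cohomological induction.
Hence $f_v$ of an induced representation is at most the sum of the $f_v$ of the factors of the inducing representation.

\begin{lem}[{\cite[Proposition 5.20]{CR}}]\label{CR}
Let $\pi$ be irreducible with $f=f_v(\pi)>0$.
Then $F_v\pi$ has a unique irreducible quotient $\widetilde F_v\pi$.
On $F_v\pi$ we have $(x-v-\hf)^f=0$, and the image of $(x-v-\hf)^{f-1}$ is isomorphic to $\widetilde F_v\pi$.
\end{lem}

The cited result applies because these functors form an $\mathfrak{sl}_2$-categorification on Harish-Chandra modules of finite length; see \cite[\S7.4]{CR} and \cite{BSW}.

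\subsection{Shifts}
Given a pair $(\pi,\sigma)$, we place the letters of $\pi$ at their values, and the letters of $\sigma$ at their values minus $h$.
From now on, the arcs of $\sigma$ and the functors applied to $\sigma$ are indexed by these positions.
The letters of $\pi$ in a coset $v+\Z$ and those of $\sigma$ in $v+\hf+\Z$ together form a \emph{word}, ordered from left to right.
For one arc of $\pi$ and one arc of $\sigma$, we define ``encloses'' using positive elements of $\hf+\Z$ in place of positive integers.

A \emph{shift} moves all the letters of one member at a position $v$ to $v\pm1$.
It is allowed when the other member has no letter at $v\pm\hf$.
Let $\Theta$ be the corresponding translation functor.
If $d$ letters are moved to the right, then $F_v^d\cong\Theta^{\oplus d!}$ by \cite{BG}, and similarly for $E_v$.
We use the translation principle (\cite[\S6]{SV}, \cite[Chapters 7--8]{Vo}) in the following form.
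\begin{itemize}
\item[(S1)] For irreducible $\pi$, the representation $\Theta\pi$ is zero or irreducible.
In the latter case its Langlands data are obtained by moving the letters, and $\Theta S(\pi)=S(\Theta\pi)$.
If the target position is empty, $\Theta$ is an equivalence.
In particular, we may move a whole word, and widen any gap in a word.
\item[(S2)] Every irreducible pair is obtained by shifts from an irreducible pair whose letters are distinct, called a \emph{regular lift}.
In it, the letters coming from one position stand in the order: right ends, tempered letters, left ends.
Two arcs with a common end lift to arcs neither of which encloses the other.
\item[(S3)] For standard modules the order is immaterial, since $\Theta$ commutes with induction.
Divide the letters at one position into two groups, keeping real tempered letters together.
After making room, place the two groups side by side in either order.
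Then the shift which merges them takes the new standard module to the old one.
\end{itemize}

\section{Reductions to the basic cases and to standard modules}
Let $\sigma^c$ be the twist of $\sigma$ by complex conjugation of matrices.
It is isomorphic to $\sigma^\vee$ when $\sigma$ is irreducible, and $([a,b]\rtimes\sigma)^c=[-b,-a]\rtimes\sigma^c$.
For arbitrary $\pi$ and $\sigma$, we define $m(\pi,\sigma)$ using forms on $\pi\otimes\sigma^c$.
Applying $c$ exchanges the roles of $\pi$ and $\sigma$, and replaces $\omega$ by its dual.
So all statements below remain true with the roles exchanged.

The next theorem combines the multiplicity formula \cite[Theorem 1]{Ch} with the tempered case \cite{X1,X3}.

\begin{thm}\label{std}
For any pair of $L$-parameters, there is exactly one $(\pi,\sigma)$ in the Vogan $L$-packet, on a relevant pure inner form, with $m(S(\pi),S(\sigma))\neq0$.
It is given by the root number character, and $m(S(\pi),S(\sigma))=1$.
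\end{thm}

For $t\in\hf+\Z$, the root number of $\chi_t$ is the sign of $t$, for a suitable additive character \cite[\S2]{GGP2}.
A character and its conjugate dual together contribute $1$.
We obtain the following.
\begin{itemize}
\item[(P)] For fixed dimensions, the value of the root number character at a free letter $w$ of one member records exactly the parity of the number of free letters of the other member to the left of $w$.
\end{itemize}

A \emph{pad} is a unitary character $|\cdot|^{it}$ with $t$ in general position with respect to the finitely many representations under discussion.
Its ends lie in new words.
Induction from a pad preserves irreducible representations and standard modules, and does not affect $(*)$ or $(*')$.
By \cite[Theorem 2 (1)]{Ch}, padding the smaller member up to a basic pair does not change $m$.
The same holds for padding the smaller member of a basic pair in case (B), or both members in case (FJ).
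We therefore work only with basic pairs, and add pads whenever we wish.
In case (B), either member can in this way be made the larger one.

An \emph{enlargement} of a basic pair by an arc $\delta$ is the following operation.
In case (B), the smaller member $\tau$ is replaced by $\delta\rtimes\tau$.
In case (FJ), either member $\tau$ is replaced by $\delta\rtimes\tau$, and the other member is padded.
Let $V^+$ be the enlarged space.

In case (B), the other group has an open orbit on the isotropic lines of $V^+$.
In case (FJ), two non-orthogonal isotropic lines $L,L'$ give a mixed model $\mathcal S(\C)\otimes\omega$ of the Weil representation of $\U(V^+)$.
The open orbit then consists of such $L,L'$ together with a nonzero value of the variable in $\C$.
In both cases, we may restrict an invariant form to sections with compact support in the open orbit.
By Frobenius reciprocity, this gives an invariant form for the original pair.

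\begin{prop}\label{inj}
Restriction to the open orbit is injective if $\delta$ is a pad, or if the span of $\delta$ is non-negative and at least as large as every span in every constituent of the other member.
The same holds with the other member tensored by $V^+$, provided the tensor product satisfies the hypothesis.
\end{prop}
\begin{proof}
This is how \cite[Theorem 2 (1), (2)]{Ch} is proved; see also \cite{X2}.
We recall the reason.
In case (B), take a nonzero form supported on the closed orbit.
By Borel's lemma, it pairs the other member with a representation induced from $\delta|\cdot|^{1/2}z^i\bar z^j$, for some $i,j\geq0$.
The inverse of this character is then an exponent of a Jacquet module of the other member.
This is impossible if its span exceeds all the Langlands spans \cite{HS}, or if it is in general position.

In case (FJ), the jets at the origin in $\mathcal S(\C)$ give the same characters, twisted by $\chi_h$.
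Away from the origin, the locus $L'=L$ is excluded by the central character of the Heisenberg group.
The rest of the locus $L'\subset L^\perp$ would give a Jacquet exponent determined by the new pad up to a countable set, and is excluded as well.
\end{proof}

\section{Preparations for the proof of Theorem \ref{main}}

\subsection{An identity for multiplicities}
Let $(\tau_1,\tau_2)$ be $(\pi,\sigma^c)$ or $(\sigma^c,\pi)$, ordered so that the underlying spaces satisfy $V_1\supset V_2$.
Let $M$ be the space of $\U(V_2)$-invariant forms on $\tau_1\otimes\tau_2$, and $\HH_i$ that on $V_i\otimes\tau_1\otimes\tau_2$.
In case (FJ), a factor $\omega$ is included.
These spaces are finite-dimensional.
The operator $x$ on $V_i\otimes\tau_i$ induces an operator $x_i$ on $\HH_i$.
We put $y=\hf-h-x_2$.

In case (B), write $V_1=V_2\oplus\C e_0$.
Define $\iota\colon M\to\HH_1$ by $\iota\ell=e_0^*\otimes\ell$, and let $q\colon\HH_1\to M$ be evaluation at $e_0$.
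Then $\HH_1=\HH_2\oplus\iota M$.
Invariance of the forms, together with $\sum_{i,j}e_{ji}e_{ij}=\dim V_2$ on $V_2$, shows that
\begin{equation}\label{compB}
\text{$y$ is the compression of $x_1$ to $\HH_2$.}
\end{equation}

In case (FJ), the element $E_{ij}$ acts on $\omega$ by $a_i^*a_j+(h+\hf)\delta_{ij}$, where $[a_i,a_j^*]=\delta_{ij}$.
Let $\iota$ and $q$ be induced by the maps $e_j\otimes\varphi\mapsto a_j^*\varphi$ and $\varphi\mapsto\sum_ie_i\otimes a_i\varphi$.
Here $\HH_1=\HH_2$, and the same computation gives
\begin{equation}\label{compFJ}
y=x_1+\iota q.
\end{equation}

Put $R(z)=q(z-x_1)^{-1}\iota$ in case (B), and $R(z)=1-q(z-x_1)^{-1}\iota$ in case (FJ).
In both cases,
\begin{equation}\label{det}
\det R(z)=\det(z-y)/\det(z-x_1).
\end{equation}

\begin{lem}\label{R}
If $\tau_1$ and $\tau_2$ have infinitesimal characters $(\lambda_i)$ and $(\mu_j)$, then $R(z)$ is the scalar
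\[
\prod_j(z+\mu_j+h)\Big/\prod_i(z-\lambda_i-\hf).
\]
For generalized infinitesimal characters, this is the only eigenvalue of $R(z)$.
\end{lem}
\begin{proof}
The coefficients of $R(z)$ at infinity are given by $\U(V_2)$-invariant elements of the enveloping algebra of $\U(V_1)$, tensored with the Weyl algebra in case (FJ).
By classical invariant theory, these invariants are generated by the centers of the enveloping algebras of the two groups, the second being embedded diagonally in case (FJ).
So the coefficients act through universal polynomials in $\lambda$ and $\mu$.

For compact groups and highest weights which interlace strictly, $\dim M=1$.
By Pieri's rule, $x_1$ and $x_2$ then have the simple eigenvalues $\lambda_i+\hf$ and $\mu_j+\hf$.
Thus \eqref{det} proves the formula on a Zariski dense set.
\end{proof}

From now on, $w=v+\hf$.
We write $d$ for the number of letters of $\pi$ at $v$, and $d'$ for the number of letters of $\sigma$ at $w$.
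These letters correspond to letters $v_i$ of $\tau_i$, of multiplicities $d_i$, with $v_1+v_2+h=-\hf$.
Put $z_0=v_1+\hf$.

\begin{cor}\label{id}
We have
\[
m(F_v\pi,\sigma)-m(\pi,E_w\sigma)=(d-d')\,m(\pi,\sigma).
\]
In particular, shifts do not change $m$.
\end{cor}
\begin{proof}
Take orders at $z_0$ in \eqref{det}.
If $d'=0$, iteration gives $m(F_v^d\pi,\sigma)=d!\,m(\pi,\sigma)$.
The other shifts are treated in the same way.
\end{proof}

\begin{lem}\label{del}
Let $\pi,\sigma$ be irreducible with $m(\pi,\sigma)\neq0$.
Let $\delta$ be a proper arc of either member which is not enclosed by an arc of either member.
Then the pair of parameters obtained by deleting $\delta$ is distinguished.
\end{lem}
\begin{proof}
Pass to a regular lift, where $\delta=[a,b]$ is still not enclosed.
Move $a$ and all letters to its left by $-N$, and $b$ and all letters to its right by $N$.
For large $N$, the span of $\delta$ is about $2N$, and all other spans are at most about $N$.
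If, say, $\delta$ belongs to $\pi$, then $\pi$ is a quotient of $\delta\rtimes\pi'$, where $\pi'$ is irreducible with the remaining Langlands data.
Proposition \ref{inj} gives $m(\pi',\sigma)\neq0$.
Now shift back.
\end{proof}

\subsection{The minimal polynomial of an invariant form}
Assume that $\tau_1$ and $\tau_2$ have infinitesimal characters and that $M=\C\ell\neq0$.
Let $p$ be the minimal polynomial of the vector $\iota\ell$ under $x_1$, and let $\kappa$ be the multiplicity of its root $z_0$.
Equivalently, $\kappa$ is the order of the pole of $(z-x_1)^{-1}\iota\ell$ at $z_0$.
We put
\[
\rho=d_1-\kappa.
\]
Lemma \ref{R} gives $\kappa\geq d_1-d_2$, so that
\begin{equation}\label{upper}
\rho\leq\min(d,d').
\end{equation}
In case (FJ) we have $(z-y)^{-1}\iota\ell=R(z)^{-1}(z-x_1)^{-1}\iota\ell$.
Hence $\rho$ does not depend on the order of $\tau_1$ and $\tau_2$.

\begin{prop}\label{rec}
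Enlarge $\tau_i$ by $[a,b]$, and let $\tau_j$ be the other member.
Assume that the new pair has a unique invariant form up to a scalar, and that it restricts to $\ell$.
Put $\alpha=1$ if $a=v_i$, and $\alpha=0$ otherwise.
Then the new value of $\rho$ satisfies
\[
\rho^+\leq\min(\rho+\alpha,d_j).
\]
Equality holds if restriction to the open orbit is injective after tensoring with $V^+$.
\end{prop}
\begin{proof}
Put $\beta=1$ if $b=v_i$, and $\beta=0$ otherwise.
After tensoring with $V^+$, the invariant forms on the open orbit make up the space $\widetilde\HH$ of $\U(V_2)$-invariant forms on $V^+\otimes\tau_1\otimes\tau_2$ (with a factor $\omega$ in case (FJ)).
Our operators are differential operators, so they act on $\widetilde\HH$ compatibly with restriction.
Restriction can only lower the order of a pole.
It is therefore enough to prove equality for the order computed in $\widetilde\HH$.

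Let $L$ be the isotropic line which defines the induction.
The flag $L\subset L^\perp\subset V^+$ gives a filtration of $V^+\otimes([a,b]\rtimes\tau_i)$ which is stable under $x$.
On the three graded pieces, $x$ acts by $b+\hf$, by the operator $x$ of $\tau_i$, and by $a+\hf$.

\emph{Case (B).}
Here $i=2$.
Write $V^+=V_1\oplus\C e_+$ and $L=\C(e_++e_0)$.
Then $\widetilde\HH=\HH_1\oplus\C\ell_+$ with $\ell_+=e_+^*\otimes\ell$.
Put $\xi=\hf-x$.
We need the multiplicity of $z_0=-v_2$ in the minimal polynomial $p^+$ of $\ell_+$ under $\xi$.
We know that:
\begin{itemize}
\item the compression of $\xi$ to $\HH_1$ is $x_1$, as in \eqref{compB};
\item $\ell_+-\iota\ell$ vanishes on $L^\perp$, so it is an eigenvector of $\xi$ with eigenvalue $-a$;
\item the forms vanishing on $L$ make up a $\xi$-stable hyperplane $\mathcal K$, which does not contain $\ell_+$, and $\xi=-b$ on $\widetilde\HH/\mathcal K$.
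\end{itemize}
By the first two facts, the component of $\xi\ell_+$ in $\HH_1$ is $g=(x_1+a)\iota\ell$.
Identify $\HH_1$ with $\mathcal K$ by $k\mapsto k-q(k)\ell_+$, where we identify $M$ with $\C$.
Then $(\xi+b)\ell_+$ corresponds to $g$, and $\xi$ corresponds to
\[
\xi'k=x_1k-q(k)g.
\]
The vector $g$ generates the same subspace under $\xi'$ as under $x_1$.
On it, $x_1$ has characteristic polynomial $p_1=p/\gcd(p,z+a)$.
Hence $\xi'$ has characteristic polynomial
\[
p_1(z)\bigl(1+q(z-x_1)^{-1}g\bigr)=p_1(z)(z+a)R(z).
\]
We conclude that
\[
p^+=(z+b)\cdot\mathrm{lcm}(p,z+a)\cdot R.
\]
The multiplicity of $z_0$ is $\beta+\max(\kappa,\alpha)+d_2-d_1$.
Subtracting it from $d_2+\alpha+\beta$ gives $\min(\rho+\alpha,d_1)$.

\emph{Case (FJ).}
We may assume $i=1$.
The decomposition $V^+=L\oplus V_1\oplus L'$ gives $\widetilde\HH=\C\oplus\HH_1\oplus\C$.
The new operator $x_1^+$ is lower triangular, with diagonal $(b+\hf,x_1,a+\hf)$.
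The new operator $y^+$ is upper triangular, and its two corner diagonal entries are in general position, since they come from the pad.
The new $\iota\ell$ and $q$ have the form $(s,\iota\ell,s')$ and $(t,q,t')$.
By \eqref{compFJ}, their product is $y^+-x_1^+$.
This determines the entries of $x_1^+$ below the diagonal.
It also shows that $s,s'\neq0$, and that $\gamma(z)=z-b-\hf-st$ does not vanish at $z_0$.
Solving the triangular system, we get
\[
(z-x_1^+)^{-1}(s,\iota\ell,s')=\frac1{z-b-\hf}
\left(s,\ \gamma(z)(z-x_1)^{-1}\iota\ell,\ \frac{s'\gamma(z)R(z)}{z-a-\hf}\right).
\]
The order of the pole at $z_0$ is $\beta+\max(\kappa,d_1-d_2+\alpha)$.
Subtracting it from $d_1+\alpha+\beta$ gives $\min(\rho+\alpha,d_2)$.
\end{proof}

In particular, padding does not change $\rho$.
When $m(S(\pi),S(\sigma))=1$, we write $\rho(\pi,\sigma)$ for the invariant of the pair of standard modules.
With enough pads, this pair is obtained from a tempered pair by successive enlargements.
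Propositions \ref{inj} and \ref{rec}, together with (L2), give the following rule.

\begin{cor}[The count]\label{count}
Start with the value $\rho_0$ for the tempered parts of $\pi$ and $\sigma$.
Add the proper arcs one at a time, in any order in which the spans are non-decreasing, and update the value as follows.
\begin{itemize}
\item An arc of $\pi$ with left end $v$ adds $1$, unless the value already equals the number of letters of $\sigma$ present at $w$.
\item An arc of $\sigma$ with right end $w$ adds $1$, unless the value already equals the number of letters of $\pi$ present at $v$.
\item Any other arc adds nothing.
\end{itemize}
The final value is at least $\rho(\pi,\sigma)$.
It equals $\rho(\pi,\sigma)$ if all proper arcs have span at least $1$, and the span of each proper arc of $\pi$ differs by at least $1$ from that of each proper arc of $\sigma$.
\end{cor}

\subsection{Irreducible pairs}
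\begin{lem}\label{head}
Let $\pi,\sigma$ be irreducible with $m(\pi,\sigma)\neq0$.
Then
\[
d-d'\leq d-\rho(\pi,\sigma)\leq f_v(\pi)\leq d.
\]
If $d-\rho(\pi,\sigma)=f_v(\pi)>0$, then $m(\widetilde F_v\pi,\sigma)\neq0$.
\end{lem}
\begin{proof}
We may assume $\tau_1=\pi$, so that $d-\rho=\kappa$.
The inequalities follow from \eqref{upper} and Lemma \ref{CR}.
If $\kappa=f_v(\pi)>0$, then $\iota\ell$ is nonzero on the image of $(x-v-\hf)^{\kappa-1}$ in $F_v\pi$.
\end{proof}

\begin{lem}\label{temp}
Let $\pi,\sigma$ be irreducible tempered with $m(\pi,\sigma)\neq0$, and put $\rho_0=\rho(\pi,\sigma)$.
Then $0\leq\rho_0\leq\min(d,d')$.
Moreover:
\begin{enumerate}
\item if $v$ is real and $d\geq2$, then $\rho_0<d$;
\item if $v$ is good for $\phi$, $d,d'\geq1$, and $v+1$ is not a letter of $\pi$, then $\rho_0\geq1$.
\end{enumerate}
\end{lem}
\begin{proof}
The first assertion follows from \eqref{upper} and Lemma \ref{head}.

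In (1), $\pi$ is a direct summand of $[v,v]\rtimes\pi'$ with $\pi'$ irreducible tempered.
Propositions \ref{inj} and \ref{rec} give $\rho_0\leq(d-2)+1$.

In (2), there is an irreducible tempered $\pi'$ with $E_{v+1}\pi'=\pi$, obtained by moving one free letter from $v$ to $v+1$.
By adjunction, $\pi'=\widetilde F_v\pi$.
If $\rho_0=0$, then $m(\pi',\sigma)\neq0$ by Lemma \ref{head}.
This contradicts (P) at $w$.
\end{proof}

\section{Proof of sufficiency}
\begin{prop}\label{suff}
Let $\phi$ and $\phi'$ be $L$-parameters which are sums of characters $\chi_u|\cdot|^{j/2}$ with $j\in\Z$.
Let $(\pi,\sigma)$ be the pair in Theorem $\ref{std}$.
If $(*)$ holds, then $m(\pi,S(\sigma))\neq0$.
If $(*')$ holds as well, then $m(\pi,\sigma)\neq0$.
\end{prop}

The second assertion follows from the first.
Indeed, the unique form on the standard modules then descends to the Langlands quotient in each variable.
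For the rest of this section, we assume $(*)$ and suppose that $m(\pi,S(\sigma))=0$.

\subsection{A constituent carrying the form}
Pass to a regular lift.
A composition series of the kernel of $S(\pi)\to\pi$ contains consecutive terms $K_0\subset K_1$ such that
\[
m(S(\pi)/K_0,S(\sigma))\neq0,\qquad m(S(\pi)/K_1,S(\sigma))=0.
\]
Thus the invariant form induces a nonzero form for $\pi_1=K_1/K_0$ and $S(\sigma)$.
By Corollary \ref{id}, this remains true after any shifts, and after modifying $S(\sigma)$ as in (S3).
In particular, no shift kills $\pi_1$.
We keep the same names for the shifted representations.

A polynomial in $x$ which kills $\iota\ell$ also kills the induced form on $V\otimes\pi_1$.
Hence, in any arrangement of the letters,
\begin{equation}\label{mono}
\rho(\pi_1,\sigma)\geq\rho(\pi,\sigma).
\end{equation}

In the original arrangement all spans are integers.
There we define $l_j(v)$, for $j\geq1$, as the number of arcs of $\pi$ with left end $v$ and span at least $j$.
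We define $r(v)$ as the number of proper arcs of $\pi$ with right end $v$.
Let $l_j^1(v)$ and $r^1(v)$ be the same numbers for $\pi_1$.

To apply \eqref{mono}, let $X$ be either the set of all letters of $\pi$ at $v$, or the set of left ends of proper arcs among them.
Let $Y$ be a set of letters of $\sigma$ at $w$, containing all or none of the real tempered ones.
By (S1)--(S3), we can arrange that $X$ and $Y$ occupy two adjacent positions by themselves.
The other letters from $v$ stand to their left, and the other letters from $w$ stand to their right.
We widen all other gaps so that equality holds in Corollary \ref{count}.
We call this the \emph{test} $(X,Y)$.
Arcs will still be named by their original positions.

\subsection{Three tests}
\begin{lem}\label{t1}
We have $l^1_j(v)\geq l_j(v)$ in each of the following cases: $j\geq3$; $j=2$ and $\varepsilon(v+1)=0$; $j=1$ and $v\notin\R$.
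\end{lem}
\begin{proof}
By $(*)$, the arcs $[v,b]$ of $\pi$ of span at least $j$ have distinct companions $[v+\hf,b-\hf]$ among the arcs of $\sigma$.
Let $Y$ consist of the left ends of these companions, and let $X$ consist of all letters at $v$.
If $v\notin\R$, the other ends lie in a different word.
We move that word far to the right, so that all letters in $X\cup Y$ become left ends of proper arcs.
In all cases, $\rho_0=0$ for both $\pi$ and $\pi_1$.

In the count for $\pi$, consider the last moment at which the value equals the number of letters of $Y$ present.
Every companion added later is followed by its own arc, which adds $1$.
So the final value is $|Y|=l_j(v)$.

In the count for $\pi_1$, the value increases only at arcs which have their left end in $X$ and enclose a companion.
There are at most $l^1_j(v)$ of these.
Now apply \eqref{mono}.
\end{proof}

For the next two tests, $v$ is real, and $Y$ contains the set $Y_0$ of all tempered letters and all left ends at $w$.
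Consider the moment when an arc of $\pi$ with left end $v$ and original span $i$ is added.
The arcs of $\pi$ with left end $v$ which are present have original span at most $i$.
All arcs of $\sigma$ with left end $w$ and original span less than $i$ are present.
Summing the inequalities $(*)$, we find at this moment that
\begin{equation}\label{supply}
\#\{\text{left ends of proper arcs of $\pi$ present at $v$}\}+\varepsilon(v)\leq\#\{\text{letters of $Y_0$ present}\}.
\end{equation}

\begin{lem}\label{t2}
For real $v$ we have $l_1^1(v)\geq l_1(v)-1$.
If $v$ is not good for $\phi$, then $l_1^1(v)\geq l_1(v)$.
\end{lem}
\begin{proof}
Let $X$ consist of the left ends of proper arcs at $v$, and let $Y=Y_0$.
By \eqref{supply}, the count for $\pi$ ends at $|X|$.
By \eqref{mono}, so does the count for $\pi_1$.

No proper arc of $\sigma$ has its right end in $Y$.
Hence, in the count for $\pi_1$, the number of letters of $X$ present minus the value never decreases.
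It increases at each proper arc with right end in $X$.
By Lemma \ref{temp} (1), it is positive from the start if $X$ contains two tempered letters of $\pi_1$.
So, for $\pi_1$, all letters of $X$ are left ends of proper arcs, except for at most one tempered letter.
A single tempered letter at a real position is free, so the exception requires $v$ to be good.
\end{proof}

\begin{lem}\label{t3}
If $\varepsilon(v)=1$, then $r^1(v)\leq r(v)$.
\end{lem}
\begin{proof}
Put $k=n_0(v)$.
Then $\sigma$ has exactly $k-1$ arcs $C=[v-\hf,v+\hf]$.
Let $X$ consist of all letters at $v$, and let $Y$ consist of $Y_0$ and the right ends of these arcs.

We claim that, throughout the count for $\pi$, the value is at least $1+i+j$.
Here $i$ is the number of arcs $C$ present, and $j$ is the number of arcs of $\pi$ present with left end $v$.
At the start this follows from Lemma \ref{temp} (2), because $n_0'(w)\geq1$ by $(*)$.
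If adding an arc $C$ does not increase the value, then the value is at least $k+j\geq1+i+j$.
If adding an arc with left end $v$ does not increase it, then it is at least $i+(j+1)$ by \eqref{supply}.
This proves the claim, and shows that $|X|-\rho(\pi,\sigma)\leq r(v)$.

In the count for $\pi_1$, every proper arc with right end in $X$ begins to the left of $C$, so it is added after all the arcs $C$.
Hence $|X|-\rho(\pi_1,\sigma)\geq r^1(v)$.
Now apply \eqref{mono}.
\end{proof}

\subsection{Completion of the proof}
We return to the original arrangement.
By Lemma \ref{t1}, the arcs with non-real ends contribute at least as much to $\|\pi_1\|^2$ as to $\|\pi\|^2$.

For real $v$ and $j\geq1$, put
\[
N(v,j)=\sum_{i\geq0}l_{j+i}(v-i).
\]
This is the number of arcs of $\pi$ in the word of $v$ which contain the interval from $v$ to $v+j$.
Define $N^1(v,j)$ likewise for $\pi_1$.
We claim that $N^1(v,j)\geq N(v,j)$.
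By Lemmas \ref{t1} and \ref{t2}, this remains to be shown only for good $v$, when $j=1$, or when $j=2$ and $\varepsilon(v+1)=1$.
We use induction on $v$ from the left.

First let $j=1$.
We have $N^1(v,1)=N^1(v-1,2)+l^1_1(v)$.
If $n_0'(w)=0$, then $(*)$ gives $l_1(v)=l_2(v)$ and $\varepsilon(v+1)=0$, and we conclude by Lemma \ref{t1}.
If $n_0'(w)>0$, then Lemma \ref{t2} gives $N^1(v,1)\geq N(v,1)-1$.
Modulo $2$, the number of letters of $\pi$ to the left of $w$ equals $N(v,1)$ plus the number of free ones.
The same holds for $\pi_1$, which has the same letters.
So (P) gives $N^1(v,1)\equiv N(v,1)\bmod2$, and hence $N^1(v,1)\geq N(v,1)$.

Next let $j=2$ and $\varepsilon(v+1)=1$.
By Lemma \ref{t3},
\[
N^1(v,2)=N^1(v,1)-r^1(v+1)\geq N(v,1)-r(v+1)=N(v,2).
\]
This proves the claim.

The arcs with real ends contribute $\sum_v\bigl(N(v,1)+2\sum_{j\geq2}N(v,j)\bigr)$ to $\|\pi\|^2$, and similarly for $\pi_1$.
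Therefore $\|\pi_1\|\geq\|\pi\|$, which contradicts (L1).
This proves Proposition \ref{suff}.

\section{Proof of necessity}
In Lemmas \ref{n1}, \ref{n2} and \ref{n3}, the pair $(\phi,\phi')$ is distinguished and comes from a pair of $A$-parameters.

\subsection{Long arcs}
\begin{lem}\label{n1}
We have $n_j(u)\leq n'_{j-1}(u)$ if $j\geq3$, or if $j\geq1$ and $u\notin\R$.
\end{lem}
\begin{proof}
By Lemma \ref{del}, we may delete all arcs of span greater than $j$, and then the arcs of $\sigma$ of span $j$.
Put $k=n_j(u)$, $A=\chi_u|\cdot|^{j/2}=[a,b]$ and $B=[a+1,b-1]$.
Since $\phi$ came from an $A$-parameter, it contains $B$ at least $k$ times.
If $u\notin\R$, we move the word of $b$ far to the right, so that all its letters become right ends of proper arcs.
We keep the same notation.

No arc of $\pi$ other than $A$ encloses $B$.
Hence $S(\pi)\cong A^{\times k}\times B^{\times k}\rtimes S'$ for a standard module $S'$.
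So $\pi$ is a quotient of $\eta(A,B)\rtimes S'$, where $\eta(A,B)$ is the Langlands quotient of $A^{\times k}\times B^{\times k}$.

In the word of $b$, shift every letter at or to the right of $b-\hf$ by $1$.
The arc $A$ becomes $A_1=[a,b+1]$, and the positions $b-\hf$ and $b$ become empty.
Put $B_1=[a+1,b]$ and
\[
\Pi=\eta(A_1,B_1)\rtimes S'.
\]
This is a quotient of a standard module.
The shift from $b$ to $b-1$ takes $\Pi$ to $\eta(A_1,B)\rtimes S'$, so $m(\Pi,\sigma)\neq0$.

We compute $\rho$ for $v=b$.
The representation $\eta(A_1,B_1)$ is a constituent of the product of $k$ copies of the finite-dimensional quotient of $A_1\times B_1$.
That quotient is killed by $F_b$.
Hence $F_b\Pi=0$, and $\rho=k$.

On the other hand, the only letters of $\Pi$ at $b$ are the right ends of the arcs $B_1$.
Run the count, adding the arcs of $\sigma$ first when spans are equal.
It starts at $0$, and increases only at arcs of $\sigma$ which have right end $b+\hf$ and enclose $B_1$.
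After our deletions, these come from the $n'_{j-1}(u)$ arcs $[a+\hf,b-\hf]$.
So $k\leq n'_{j-1}(u)$.
\end{proof}

\subsection{Short arcs}
\begin{lem}\label{wall}
Let $\pi,\sigma$ be irreducible with $m(\pi,\sigma)\neq0$, and let $v$ be real.
Suppose that the proper arcs of $\pi$ are $k$ copies of $[v-1,v+1]$, $l$ copies of $[v,v+1]$ and $k'$ copies of $[v,v+2]$.
Suppose also that $n_0(v)\geq k$, that $n_0(v+1)\geq k'$, and that $l$ is even unless $v$ is good.
Then
\[
d'\geq k+l+k'.
\]
If equality holds and $n_0(v)>k$, then $m(\widetilde F_v\pi,\sigma)\neq0$.
\end{lem}
\begin{proof}
We have $d=n_0(v)+l+k'$.
By Lemma \ref{head}, it suffices to show that $f_v(\pi)\leq n_0(v)-k$.

From the parameter of $\pi$ we extract the following, in this order and as often as possible:
\begin{itemize}
\item two equal arcs of span $2$ and two tempered letters at their center, which give a character of $\GL_3(\C)$;
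\item one arc of span $2$ and two tempered letters at its center, which give a character of $\GL_2(\C)$;
\item two arcs $[v,v+1]$, which give a character of $\GL_2(\C)$;
\item two tempered letters $\bar u,u$, which give a character of $\GL_1(\C)$.
\end{itemize}
Let $\eta_1,\dots,\eta_s$ be these characters.
For some irreducible $\pi'$ with the remaining parameter, $\pi$ is a constituent of the representation induced from the standard modules of the $\eta_i$ and of $\pi'$.
By (L1), it is then a constituent of $\eta_1\times\dots\times\eta_s\rtimes\pi'$.

The free letters of $\pi'$ are distinct, and so are its arcs.
Each arc of span $2$ has a free letter at its center, and there are no arcs unless $v$ is good.
We now use Vogan's classification by lowest $K$-types (\cite[Chapter 6]{Vo}, \cite[Chapter X]{KV}).
It realizes $\pi'$ as a constituent of a representation cohomologically induced from a Langlands quotient of a Levi subgroup with one factor for each center.
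Here the factors are $\U(2,1)$, $\U(1,2)$, $\U(1,1)$ or $\U(1)$, and the Langlands quotient is a character.

The letters of a character of a unitary group form one segment of consecutive numbers.
Those of a character of $\GL_i(\C)$ form two such segments.
On a character, $F_v$ can move only a letter $v$ which is the largest in its segment.
In our list there are exactly $n_0(v)-k$ such segments.
The Leibniz rule gives the required bound.
\end{proof}

\begin{lem}\label{n2}
If $u$ is real and $n_2(u)>n_1'(u)$, then $\varepsilon(u)=1$.
\end{lem}
\begin{proof}
Suppose not.
Put $A=[u-1,u+1]$, $C=[u-\hf,u+\hf]$, $T=n_0(u)$ and $w=u+\hf$.
Note that $T\geq n_2(u)$.
By Lemma \ref{del}, there is an irreducible pair with $m(\pi,\sigma)\neq0$ such that, for some $k$:
\begin{itemize}
\item the proper arcs of $\pi$ are $k$ copies of $A$, and those of $\sigma$ are $k-1$ copies of $C$;
\item $\pi$ has $T$ letters at $u$, and $1\leq k\leq T$;
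\item either $k<T$, or $u$ is not good.
\end{itemize}
Among all such pairs, choose one for which the number $d'$ of letters of $\sigma$ at $w$ is minimal.
By (S1) and (S2), we may move the tempered letters of $\pi$ at $u+1$ to the right.
Then $\pi$ has exactly $k$ letters at $u+1$.

We first show that $d'\leq k$.
Otherwise, widen the gap between $u$ and $w$ so that $C$ has span $N\geq2$, and keep the same names for the positions.
Corollary \ref{id}, with the roles exchanged, gives $m(\pi,F_w\sigma)\geq d'-k>0$.
So $m(\pi,\sigma_1)\neq0$ for some constituent $\sigma_1$ of $F_w\sigma$.
By (L2), the spans of $\sigma_1$ sum to at most $(k-1)N+1$.
Hence $\sigma_1$ has $k_1-1$ arcs $C$, with $k_1\leq k$.
None of its other proper arcs is enclosed by $A$.
Delete them, delete $k-k_1$ copies of $A$, and close the gap.
The result contradicts the minimality of $d'$.

By Lemma \ref{wall}, we have $d'=k$.
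So $\sigma$ has exactly one tempered letter at $w$.
This letter is free, so $u$ is good, and hence $k<T$.
Lemma \ref{wall} now gives $m(\pi_1,\sigma)\neq0$ for $\pi_1=\widetilde F_u\pi$.

Let $\pi_0$ be the tempered part of $\pi$.
The representation $\pi_1$ is a quotient of $A^{\times k}\rtimes F_u\pi_0$, and hence of $A^{\times k}\rtimes\tau$ for a constituent $\tau$ of $F_u\pi_0$.
By (L2), $\tau$ has at most one proper arc, and its span is $1$.
Now $\pi_1$ has one letter fewer than $\pi$ to the left of $w$.
By (P), the numbers of free letters to the left of $w$ have the same parity.
Therefore the proper arcs of $\pi_1$ are $k$ copies of $A$ and one arc $[u,u+1]$.

Finally, change the parameter of $\sigma$ by moving its free letter at $w$ to $w+1$, and by replacing one pad with another copy of $C$.
Since $\pi$ has no free letter at $u+1$, (P) shows that the pair selected by Theorem \ref{std} is $(\pi,\sigma_2)$, with the same $\pi$.
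This pair satisfies $(*)$ and $(*')$, because $n_2(u)=n_1'(u)=k\leq T$.
So $m(\pi,\sigma_2)\neq0$ by Proposition \ref{suff}.
As $\sigma_2$ again has $k$ letters at $w$, Lemma \ref{wall} gives $m(\pi_1,\sigma_2)\neq0$.

Delete all the arcs $A$, and then all the arcs $C$.
We obtain a distinguished pair whose only proper arc is $[u,u+1]$, and whose second member has no letter at $w$.
This contradicts Lemma \ref{wall}.
\end{proof}

\begin{lem}\label{n3}
For real $w$, we have $n_1(w)+\varepsilon(w-\hf)+\varepsilon(w+\hf)\leq n_0'(w)$.
\end{lem}
\begin{proof}
Put $v=w-\hf$, and
\[
k=\varepsilon(v)n_2(v),\qquad l=n_1(w),\qquad k'=\varepsilon(v+1)n_2(v+1).
\]
In $\pi$, retain $k$ arcs $[v-1,v+1]$, $l$ arcs $[v,v+1]$ and $k'$ arcs $[v,v+2]$.
In $\sigma$, retain the proper arcs which these enclose.
By Lemma \ref{del}, all other proper arcs can be deleted, in decreasing order of span.
The second member then has
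\[
d'=n_0'(w)+(k-\varepsilon(v))+(k'-\varepsilon(v+1))
\]
letters at $w$.
If $v$ is not good, each $\chi_w\boxtimes S_{2i}$ has even multiplicity in $\psi$, so $l$ is even.
Lemma \ref{wall} now gives the assertion.
\end{proof}

\subsection{Completion of the proof}
\begin{proof}[Proof of Theorem $\ref{main}$]
By Lemmas \ref{n1}, \ref{n2} and \ref{n3}, a distinguished pair satisfies $(*)$.
By symmetry it satisfies $(*')$.
The converse is Proposition \ref{suff}.
Since $m(\pi,\sigma)\leq m(S(\pi),S(\sigma))$, the last assertion follows from Theorem \ref{std}.
\end{proof}

\begin{proof}[Proof of Corollary $\ref{Apacket}$]
Take
\[
\psi=(\chi_0\boxtimes S_3)\oplus\chi_1\oplus\chi_5,\qquad
\psi'=(\chi_{1/2}\boxtimes S_3)\oplus\chi_{-1/2}.
\]
This pair is not relevant.
Condition $(*)$ holds with $\varepsilon(0)=1$, because $n_0'(\pm\hf)=1$.
Condition $(*')$ holds with an exception at $\hf$, because $n_0(0)=n_0(1)=1$.
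Let $(\pi,\sigma)$ be the pair given by Theorem \ref{main}.

A member of an $A$-packet has the infinitesimal character of the associated $L$-parameter, and its Langlands exponents are bounded by those of that parameter.
The latter is a consequence of the closure relation in \cite[Chapters 19 and 22]{ABV}.
Both $\pi$ and $\sigma$ have an arc of span $2$.
So an $A$-parameter whose packet contains one of them has a summand $\chi_u\boxtimes S_k$ with $k\geq3$.
The infinitesimal characters are $(-1,0,1,1,5)$ and $(-\hf,-\hf,\hf,\tfrac32)$, which leaves only $\psi$ and $\psi'$.
\end{proof}

\end{document}
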